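\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calo}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\db}{\bar\partial}
\newcommand{\Tw}{\operatorname{Tw}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{center}
{\LARGE\bf Todd genus and pluriclosed metrics\\[2mm] on complex threefolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be a compact complex threefold with a pluriclosed (SKT) metric.
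We show that $X$ is K\"ahler whenever its Todd genus $c_1c_2/24$ is
different from $0$ and $1$. Todd genus $1$ also forces $X$ to be K\"ahler,
provided that the cup product on $H^2(X,\R)$ is non-degenerate, or $X$ has
a non-trivial finite covering, or a non-constant meromorphic function.
For twistor spaces of non-zero Todd genus, this extends Verbitsky's theorem
to all complex structures in the homotopy class of the twistor one. We also
describe the non-K\"ahler pluriclosed threefolds of positive algebraic
dimension which admit a strongly Gauduchon metric.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Pluriclosed metrics and topology}

A Hermitian form $\omega$ is {\bf pluriclosed} if $dd^c\omega=0$. By
Gauduchon's theorem, every compact complex surface has such a form. Whether
a surface is K\"ahler is decided by topology: this happens exactly when
$b_1$ is even. Moreover, Kodaira's classification shows that all non-K\"ahler
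surfaces have Todd genus $\chi(\calo)=0$ (see \cite{BHPV}).

Nothing of this kind holds for general threefolds. The twistor spaces of
Taubes \cite{Taubes} have arbitrary finitely presented fundamental groups,
and their Todd genus takes all integer values, but only two twistor spaces
are K\"ahler (\cite{Hitchin}). Verbitsky \cite{V} proved that the remaining
ones are not pluriclosed either. One may therefore hope that the theory of
surfaces extends to pluriclosed manifolds.

Several K\"ahler criteria for compact pluriclosed manifolds are now known.
Chiose \cite{Ch1} treated the Fujiki class $\mathcal C$. The Fino--Vezzoni
conjecture (balanced and pluriclosed implies K\"ahler) and the Streets--Tian
conjecture (Hermitian symplectic implies K\"ahler) were proved by Ren and
Tang \cite{RT} for threefolds, and by Chen and Zheng \cite{CZ1,CZ2} in
general. Another proof of the first one is due to Conti and Marigliano
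\cite{CM}. Ren and Tang also showed that a pluriclosed threefold is K\"ahler
if and only if its Aeppli and Bott--Chern numbers of bidegree $(0,1)$ agree.

The hypotheses of these criteria depend on the complex structure. We prove
a criterion which involves only a Chern number. All manifolds below are
connected. We write $h^{2,0}=\dim H^0(X,\Omega^2)$ and
$p_g=\dim H^0(X,K_X)$. The cup product on $H^2(X,\R)$ is called
{\bf degenerate} if some non-zero class has zero product with all of
$H^2(X,\R)$.

\begin{theorem}\label{main}
Let $X$ be a compact complex threefold with a pluriclosed metric, and assume
that $c_1c_2\neq0$. Then $X$ is K\"ahler as soon as \emph{one} of the
following conditions holds:
\begin{description}
\item[(a)] $c_1c_2\neq24$;
\item[(b)] the cup product on $H^2(X,\R)$ is non-degenerate;
\item[(c)] $\pi_1(X)$ has a proper subgroup of finite index;
\item[(d)] $X$ has a non-constant meromorphic function;
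\item[(e)] $(h^{2,0},p_g)\neq(1,0)$.
\end{description}
\end{theorem}
\begin{proof} See Section \ref{final}. \end{proof}

No other Chern number can play this role (Remark \ref{sharp}). We expect
that $c_1c_2\neq0$ alone is sufficient, but we have not been able to exclude
a non-K\"ahler threefold for which all five conditions fail.

\subsection{Twistor spaces and strongly Gauduchon metrics}

Let $M$ be a closed oriented Riemannian 4-manifold, with Euler
characteristic $\chi$ and signature $\tau$. Its twistor space
$\Tw(M)=S\Lambda^+M$ has a tautological almost complex structure, which is
integrable when $M$ is anti-selfdual. Verbitsky's argument uses the twistor
lines. When $\chi+\tau\neq0$, his conclusion holds for topological reasons.

\begin{corollary}\label{twistor}
Let $M$ be any closed oriented Riemannian 4-manifold with $\chi+\tau\neq0$,
and $J$ a complex structure on $\Tw(M)$ homotopic to the tautological almost
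complex structure. If $J$ admits a pluriclosed metric, then it admits a
K\"ahler metric.
\end{corollary}

A threefold is {\bf strongly Gauduchon} if it has a closed real 4-form with
strictly positive $(2,2)$-part. This is weaker than being balanced, and the
Fino--Vezzoni theorem fails for such threefolds. An example is the
pluriclosed nilmanifold (see \cite{FPS}) with structure equations
\[
d\zeta_1=d\zeta_2=0,\qquad
d\zeta_3=\zeta_1\wedge\zeta_2+\zeta_1\wedge\bar\zeta_1
+\tfrac12\zeta_2\wedge\bar\zeta_2 .
\]
It is a principal elliptic bundle over a torus. The strongly Gauduchon
threefolds are the main difficulty in Theorem \ref{main}, and we need the
following description of them.

\begin{theorem}\label{sG}
Let $X$ be a compact non-K\"ahler threefold which is pluriclosed and strongly
Gauduchon. Then $h^{2,0}>0$, and any two holomorphic 2-forms on $X$ are
pointwise proportional. If $X$ has a non-constant meromorphic function, then
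$X$ is bimeromorphic to an elliptic fibration over a compact surface $B$,
which is a principal bundle over a Zariski open subset of $B$. In this case
$h^{2,0}(X)=p_g(X)=p_g(B)$.
\end{theorem}

\subsection{Holomorphic forms and the space of curves}

We start from the work of Ren and Tang. On a non-K\"ahler pluriclosed
threefold it provides a non-zero closed positive $(1,1)$-current $T$ and a
holomorphic 2-form $\sigma$ such that $T+\sigma+\bar\sigma$ is exact.

In Section \ref{basic} we express the Todd genus as the index of a Dirac
operator whose Bochner formula has no torsion terms. For trivial
coefficients this is a version of Cavalcanti's Hodge theory \cite{Cav}; the
role of $dd^c\omega=0$ in index theory goes back to Bismut \cite{Bismut}.

When $\sigma=0$, the current $T$ gives a one-parameter family of line
bundles, and a non-zero index would produce too many holomorphic sections
(Section \ref{exact}). This argument is modeled on the generic vanishing
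theorem \cite{GL} and on the non-vanishing theorem of \cite{DPS}.

When $\sigma\neq0$, this family is not available. We show instead that
$\chi(\calo_X)=h^{2,0}-p_g$, and use the Monge--Amp\`ere equation, in the
spirit of \cite{Ch2}, to prove that all 2-forms define the same foliation.
This suffices in algebraic dimension zero. Otherwise the general leaf is an
elliptic curve, and Verbitsky's compactness theorem turns the foliation into
a fibration (Section \ref{forms}).

\section{Pluriclosed threefolds and twisted holomorphic forms}\label{basic}

\subsection{Pluriclosed threefolds: basic results}

From now on, $X$ is a compact complex threefold, $\omega$ a pluriclosed
Hermitian form on $X$, and $dd^c=i\partial\db$. Let $G=e^s\omega^2$ be a form
with $dd^cG=0$, given by Gauduchon's theorem. The formulas
\[
Q(x,y)=\int_Xx\wedge y\wedge\omega,\qquad \ell(x)=\int_Xx\wedge G
\]
define a bilinear form and a linear form on the Bott--Chern cohomology
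$H^{1,1}_{BC}(X,\R)$. A real $(1,1)$-form is {\bf Aeppli exact} if it is the
$(1,1)$-part of an exact form. Its product with any closed $(2,2)$-form then
has zero integral.

\begin{theorem}[Ren--Tang]\label{RT}\
\begin{description}
\item[(i)] $Q$ is negative definite on $\ker\ell$.
\item[(ii)] If $\omega$ is the $(1,1)$-part of a closed real form, then $X$ is
K\"ahler.
\item[(iii)] If $X$ is not K\"ahler, then some non-zero class in
$H^{1,1}_{BC}(X,\R)$ is Aeppli exact, and $h^{0,1}_A=h^{0,1}_{BC}+1$.
\item[(iv)] Let $\beta$ be a closed, Aeppli exact $(1,1)$-form with
$Q(\beta,\beta)\geq0$ and $\ell(\beta)>0$. Then for arbitrarily large $N$ there
are a Hermitian form $k_N$ and a smooth function $u_N$ such that $k_N-\omega$
is Aeppli exact,
\[
k_N+N\beta+dd^cu_N>0,\qquad \int_Xk_N\wedge G\leq C,
\]
where $C$ is independent of $N$. The class of $\beta$ contains a positive
current $T=\beta+dd^c\phi$.
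\end{description}
\end{theorem}
\begin{proof}
All references are to \cite{RT}. Part (i) is Lemma 3.1, and (ii) is Corollary
1.3. For (iii), see Theorem 1.1, formula (2.3) and Theorem 7.1. Part (iv) is
the construction which proves Proposition 4.1; it is summarized in \S1.3,
Step 1.
\end{proof}

Here $H^{0,1}_{BC}$ is the space of closed $(0,1)$-forms, and $H^{0,1}_A$ is
the space of $\partial\db$-closed $(0,1)$-forms modulo the $\db$-exact ones.

\begin{claim}[cf.\ {\cite[Lemma 3.3]{RT}}]\label{data}
Suppose that $X$ is not K\"ahler. Then there is a $(0,1)$-form $\alpha$ such
that $\partial\alpha$ is closed, $\sigma:=\partial\bar\alpha$ is a closed
holomorphic 2-form, and $\beta:=\partial\alpha+\db\bar\alpha$ satisfies the
assumptions of Theorem \ref{RT} (iv). We have
\begin{equation}\label{dalpha}
d(\alpha+\bar\alpha)=\beta+\sigma+\bar\sigma ,
\end{equation}
and $Q(\beta,\beta)>0$ if $\sigma\neq0$.
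\end{claim}
\begin{proof}
Represent a non-zero Aeppli exact class by $P+\bar P$, where
$P=\partial\alpha$. Comparing types in $d(P+\bar P)=0$, we get $\db P=0$.
Thus $P$ and $\sigma$ are closed. Multiply the identity
$\partial\db(\alpha\wedge\bar\alpha)=\sigma\wedge\bar\sigma-P\wedge\bar P$ by
$\omega$ and integrate:
\[
Q(\operatorname{Re}P,\operatorname{Re}P)+Q(\operatorname{Im}P,\operatorname{Im}P)
=\int_X\sigma\wedge\bar\sigma\wedge\omega\geq0 .
\]
Hence one of $\operatorname{Re}P$, $\operatorname{Im}P$ is a non-zero class of
non-negative square, and the square can be taken positive if $\sigma\neq0$.
By Theorem \ref{RT} (i), $\ell$ does not vanish on this class. It remains to
multiply $\alpha$ by a power of $i$.
\end{proof}

\subsection{A Dirac operator on $(p,0)$-forms}

Put $\theta=2i\omega$, and choose a local $(1,0)$-coframe with
$\theta=-\sum e_j\wedge\bar e_j$. We declare the monomials in $e_j,\bar e_j$
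orthonormal. For a $k$-form $y$, let $y^\dagger=(-1)^{k(k-1)/2}\bar y$; this
operation reverses products. Define a sesquilinear pairing $\mathcal B$ on
forms of mixed degree by
\[
\big[e^\theta\wedge x\wedge y^\dagger\big]_{\rm top}
=\mathcal B(x,y)\,\textstyle\prod_je_j\wedge\bar e_j .
\]
It is the Mukai pairing of $e^{i\omega}x$ with the conjugate of
$e^{i\omega}y$. Write $\Lambda^{*,q}=\bigoplus_p\Lambda^{p,q}$.

\begin{claim}\label{linalg}
Let $\pi:\Lambda^{*,1}\to\Lambda^{*,0}$ send $\bar e_j\wedge x$ to $\iota_jx$,
where $x\in\Lambda^{*,0}$ and $\iota_j$ is contraction with the vector dual
to $e_j$. Let $u,u'\in\Lambda^{*,0}$ and $w,w'\in\Lambda^{*,1}$ all have parity
$\epsilon$. Then
\[
(-1)^{\epsilon+1}\mathcal B(u+w,u'+w')
=\langle u+\pi w,\,u'+\pi w'\rangle-\langle w,w'\rangle .
\]
\end{claim}
\begin{proof}
In one variable, the forms $1$, $e$, $\bar e$ and $m=1+e\wedge\bar e$ are
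$\mathcal B$-orthogonal, with squares $-1$, $1$, $-1$, $1$. On products
$x_1\wedge x_2\wedge x_3$ of such forms, $\mathcal B$ is the product of the
one-variable pairings. No signs appear, because $\dagger$ reverses the order
of the factors. So these products are orthogonal. A product of parity
$\epsilon$ with $k$ factors of type $\bar e$ or $m$ has square
$(-1)^{3+\epsilon+k}$. The products with $k=0$ are the monomials of
$\Lambda^{*,0}$. Those with $k=1$ are the forms $w-\pi w$, where $w$ is a
monomial of $\Lambda^{*,1}$. Now write $u+w=(u+\pi w)+(w-\pi w)$.
\end{proof}

\begin{definition}
Since $\db\partial\theta=0$, the operator $\db_\theta=\db+\partial\theta\wedge$
is a holomorphic structure on the bundle $\Lambda^{*,0}$. Denote this
holomorphic bundle by $\cS$. Its holomorphic sections are called
{\bf twisted holomorphic forms}. Given a holomorphic Hermitian line bundle $L$
with Chern connection $\nabla$, define an operator on
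$\Lambda^{*,0}\otimes L$ by
\[
\cD v=\nabla^{1,0}v+\pi(\db_\theta v).
\]
It exchanges even and odd forms.
\end{definition}

\begin{proposition}\label{dirac}
The operator $\cD$ is elliptic, and
\begin{equation}\label{index}
\dim\ker\cD|_{\rm even}-\dim\ker\cD|_{\rm odd}=\chi(X,L^*).
\end{equation}
Diagonalize the curvature at each point, $i\nabla^2=\sum\lambda_j\,ie_j\wedge\bar e_j$,
and write $v=\sum v_Ie_I$. Then
\begin{equation}\label{bochner}
\|\cD v\|^2=\|\db_\theta v\|^2+\int_X\sum_I\sum_{j\notin I}\lambda_j|v_I|^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $d_\theta=\nabla+\partial\theta\wedge$. Since $\omega$ is pluriclosed,
$d_\theta^2=\nabla^2$. Extend $\mathcal B$ to $L$-valued forms using the metric
of $L$. We have $(\nabla y)^\dagger=(-1)^{\deg y}\nabla(y^\dagger)$ and
$(\partial\theta)^\dagger=\db\theta$. For $x,y$ of opposite parity this gives
\[
d(e^\theta\wedge x\wedge y^\dagger)
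=e^\theta\wedge\big(d_\theta x\wedge y^\dagger-x\wedge(d_\theta y)^\dagger\big).
\]
By Stokes' theorem,
\begin{equation}\label{stokes}
\int_X\mathcal B(d_\theta x,y)=\int_X\mathcal B(x,d_\theta y).
\end{equation}
For a section $v$ of $\Lambda^{*,0}\otimes L$, the decomposition
$d_\theta v=\nabla^{1,0}v+\db_\theta v$ is as in Claim \ref{linalg}. Applying
\eqref{stokes} to two such sections, we see that $\cD$ is formally
skew-adjoint.

Up to terms of order zero, $\cD$ is equal to $\nabla^{1,0}-(\nabla^{1,0})^*$.
Thus it is elliptic, and the index of $\cD|_{\rm even}$ is the Euler
characteristic of the complex $(\Lambda^{*,0}\otimes L,\nabla^{1,0})$. This
complex is conjugate to the Dolbeault complex of $L^*$, which proves
\eqref{index}.

It suffices to check \eqref{bochner} for $v$ of a fixed parity $\epsilon$. Take
$x=v$ and $y=d_\theta v$ in \eqref{stokes}. The left side is
$(-1)^\epsilon(\|\cD v\|^2-\|\db_\theta v\|^2)$. The right side is
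$(-1)^{\epsilon+1}\int\langle v,\pi\nabla^2v\rangle$. Finally,
$\nabla^2=\sum\lambda_je_j\wedge\bar e_j$, and
$\pi(e_j\wedge\bar e_j\wedge e_I)=-e_I$ for $j\notin I$.
\end{proof}

\subsection{Todd genus and holomorphic forms}

\begin{corollary}\label{count}
Let $W$ be the space of holomorphic 1-forms $\eta$ such that
$\partial\omega\wedge\eta$ is $\db$-exact. Then the forms in $W$, and all
holomorphic 2-forms, are closed. If $X$ is not K\"ahler, then
\[
\chi(\calo_X)=h^{2,0}-p_g-\dim W .
\]
\end{corollary}
\begin{proof}
Let $L$ be trivial. By \eqref{bochner}, $\ker\cD=H^0(X,\cS)$, and each
$v\in H^0(X,\cS)$ satisfies $\partial v=\cD v=0$.

An odd twisted holomorphic form is a sum $\eta+s$ of a $(1,0)$-form and a
$(3,0)$-form, with $\db\eta=0$ and $\db s=-\partial\theta\wedge\eta$. These
span a space of dimension $p_g+\dim W$. An even one is a sum $c+b$ of a
constant and a $(2,0)$-form, with $\db b=-2ic\,\partial\omega$. If $c\neq0$,
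then $\omega+2\operatorname{Re}(b/2ic)$ is closed, and $X$ is K\"ahler by
Theorem \ref{RT} (ii). Otherwise $b$ is a holomorphic 2-form. It remains to
apply \eqref{index}.
\end{proof}

\section{Exact positive currents}\label{exact}

\begin{proposition}\label{caseexact}
In the notation of Claim \ref{data}, assume that $\sigma=0$. Then
$\chi(\calo_X)=0$.
\end{proposition}

\begin{proof}
{\bf Step 1:} Now $\db\alpha=0$. For $t\in\C$, let $L_t$ be the trivial smooth
line bundle with the holomorphic structure $\db-it\alpha$. These bundles form
a holomorphic family, so $\chi(X,L_t^*)=\chi(\calo_X)$. For real $t$, the
metric $e^{-tu}$ on $L_t$ has curvature $t(\beta+dd^cu)$.

Since $\ell(\beta)>0$, we can choose $u$ so that the $\omega$-trace of
$\beta+dd^cu$ is a positive constant. For $t\ll0$, the mean curvature of
$\cS\otimes L_t$ is then negative definite, and $H^0(X,\cS\otimes L_t)=0$ by
the maximum principle. By Grauert's semicontinuity theorem, the set of
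$t\in\C$ with $H^0(X,\cS\otimes L_t)\neq0$ is analytic. Hence it is discrete.
Assuming $\chi(\calo_X)\neq0$, we shall show that it contains an interval.

{\bf Step 2:} Apply Demailly's regularization theorem \cite[Theorem 1.1]{Dem}
to $T=\beta+dd^c\phi\geq0$. It gives smooth functions $\phi_k$ decreasing to
$\phi$, with
\[
\beta+dd^c\phi_k\geq-f_k\omega .
\]
Here $f_k\geq0$ are uniformly bounded continuous functions, which tend to $0$
wherever the Lelong number of $T$ vanishes. In particular, $f_k\to0$ almost
everywhere. We may assume that $\phi_k\leq0$. By Skoda's integrability
theorem, there is $t_0>0$ such that $e^{-t\phi}\in L^5$ for $0<t<t_0$. Fix
such a $t$.

By \eqref{index}, the operator $\cD$ of $(L_t,e^{-t\phi_k})$ has non-zero
kernel. Choose $v_k$ in the kernel with $\int|v_k|^2e^{-t\phi_k}=1$. Then
$\int|v_k|^2\leq1$, and \eqref{bochner} gives
\begin{equation}\label{almost}
\int_X|\db_\theta v_k|^2\leq\int_X|\db_\theta v_k|^2e^{-t\phi_k}
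\leq C\int_Xf_k|v_k|^2e^{-t\phi_k}.
\end{equation}

{\bf Step 3:} The operator $\db_\theta$ of $\cS\otimes L_t$ is independent of
$k$ and has injective symbol. By \eqref{almost}, the sequence $v_k$ is bounded
in $W^{1,2}$. In real dimension 6 the embedding $W^{1,2}\subset L^{5/2}$ is
compact, so we may assume that $v_k\to v$ in $L^{5/2}$. Then
$|v_k|^2\to|v|^2$ in $L^{5/4}$. By dominated convergence,
$e^{-t\phi_k}\to e^{-t\phi}$ and $f_ke^{-t\phi_k}\to0$ in the dual space $L^5$.
Therefore $\int|v|^2e^{-t\phi}=1$, and the right side of \eqref{almost} tends
to zero. Thus $v$ is a non-zero holomorphic section of $\cS\otimes L_t$. This
holds for all $t\in(0,t_0)$, contradicting Step 1.
\end{proof}

\section{Holomorphic 2-forms and the space of elliptic curves}\label{forms}

In this section $X$ is non-K\"ahler, $\alpha,\beta,\sigma$ are as in Claim
\ref{data}, and $\sigma\neq0$. Since $Q(\beta,\beta)>0$ and $Q$ is negative
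definite on a hyperplane,
\begin{equation}\label{hodge}
Q(\beta,x)\neq0\quad\text{for every non-zero class $x$ with }Q(x,x)=0 .
\end{equation}
For any closed $(1,1)$-form $x$ we have
$\sigma\wedge\bar\sigma\wedge x=d(\sigma\wedge\alpha\wedge x)$, for reasons of
type. Hence
\begin{equation}\label{null}
\int_X\sigma\wedge\bar\sigma\wedge x=0 .
\end{equation}
Taking for $x$ the class of a divisor, we find that $\sigma$ restricts to zero
on every compact surface in $X$.

\subsection{The foliation defined by the 2-forms}

\begin{claim}\label{noW}
$W=0$. Consequently, $\chi(\calo_X)=h^{2,0}-p_g$.
\end{claim}
\begin{proof}
Let $\eta\in W$, so that $\partial\omega\wedge\eta=\db s$. The form
$x=i\eta\wedge\bar\eta$ is closed and semipositive, and $Q(x,x)=0$. By
\eqref{null}, $\eta\wedge\sigma=0$. Integrating by parts twice, we obtain, for
some constants $c,c'$,
\[
\int_Xx\wedge\partial\alpha\wedge\omega
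=\int_Xx\wedge\alpha\wedge\partial\omega
=c\int_X\bar\eta\wedge\alpha\wedge\db s
=c'\int_X\bar\eta\wedge\bar\sigma\wedge s=0 .
\]
Thus $Q(\beta,x)=0$, and the class of $x$ is zero by \eqref{hodge}. Then
$\ell(x)=0$, that is, $\eta=0$.
\end{proof}

\begin{proposition}\label{prop}
Any two holomorphic 2-forms on $X$ are pointwise proportional.
\end{proposition}

\begin{proof}
{\bf Step 1:} We construct Hermitian forms in the Aeppli class of $\omega$
whose volume is at least quadratic in their mass. Fix a volume form $\mu$ with
$\int\mu=1$, and take $N$, $k_N$ as in Theorem \ref{RT} (iv). For
$t\in[0,N]$, the form $k_N+t\beta+dd^c(tu_N/N)$ is positive. By the theorem
of Tosatti and Weinkove \cite[Corollary 1]{TW}, there are a unique Hermitian
form $g_t=k_N+t\beta+dd^c\psi_t$ and a unique constant $c(t)>0$ such that
\[
g_t^3=c(t)\mu .
\]
They depend smoothly on $t$, by the implicit function theorem.

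The derivative $\dot g_t$ is closed, and has the same Bott--Chern class as
$\beta$. Its eigenvalues $\lambda_j$ with respect to $g_t$ satisfy
$\sum\lambda_j=c'/c$. Since $g_t-\omega$ is Aeppli exact,
\[
Q(\beta,\beta)=\int_X\dot g_t^{\,2}\wedge g_t
=\frac13\int_X\sum_{j<k}\lambda_j\lambda_k\;g_t^3
\leq\frac19\int_X\Big(\sum\lambda_j\Big)^2g_t^3=\frac{(c')^2}{9c}.
\]
Therefore $\sqrt c$ is monotone, and
$|(\sqrt c)'|\geq\frac32\sqrt{Q(\beta,\beta)}$. At one of the ends of $[0,N]$
we obtain a Hermitian form $g$ such that $g-\omega$ is Aeppli exact, and
\begin{equation}\label{growth}
g^3\geq Q(\beta,\beta)N^2\mu,\qquad\int_Xg\wedge G\leq C+N\ell(\beta).
\end{equation}

{\bf Step 2:} Suppose that holomorphic 2-forms $b_1,b_2$ are linearly
independent at some point. On a small closed coordinate ball $U$ around it,
write $b_j=\iota_{\xi_j}(dz_1\wedge dz_2\wedge dz_3)$, and complete
$\xi_1,\xi_2$ to a frame $\xi_1,\xi_2,\xi_3$. The forms $b_j$ are closed by
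Corollary \ref{count}. Hence
\[
\int_Xg\wedge b_j\wedge\bar b_j=\int_X\omega\wedge b_j\wedge\bar b_j .
\]
So $\int_U|\xi_j|_g^2\,\mu=O(1)$ for $j=1,2$ as $N\to\infty$, while
$\int_U|\xi_3|_g^2\,\mu=O(N)$ by \eqref{growth}. The inequalities of Hadamard
and H\"older now give
\[
N^{2/3}\leq C_1\int_U(g^3/\mu)^{1/3}\mu
\leq C_2\prod_{j=1}^3\Big(\int_U|\xi_j|_g^2\,\mu\Big)^{1/3}\leq C_3N^{1/3},
\]
with constants independent of $N$. This is false for large $N$.
\end{proof}

\subsection{Elliptic curves and meromorphic functions}

We shall use the following result of Verbitsky.

\begin{theorem}[{\cite[\S2.3]{V}}]\label{compact}
On a compact complex manifold with a pluriclosed metric, each irreducible
component of the space of 1-cycles is compact, and the area is constant on it.
\qed
\end{theorem}

\begin{proposition}\label{fibration}
Assume that $X$ has a non-constant meromorphic function. Then, after a
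sequence of blow-ups, there is an elliptic fibration $f:X\to B$ over a smooth
compact surface, which is a principal bundle over a Zariski open subset of
$B$. Moreover, $h^{2,0}(X)=p_g(B)=p_g(X)$, and so $\chi(\calo_X)=0$.
\end{proposition}

\begin{proof}
We are free to blow up smooth centers and pull back $\alpha$, $\beta$, $\sigma$
and $T$. Indeed, the blow-up has a pluriclosed metric which differs from the
pullback of $\omega$ by a closed form (\cite{FT}). Since $\beta$ is closed and
Aeppli exact, $Q(\beta,\beta)$ does not change, and \eqref{hodge} remains
true. The spaces of holomorphic forms do not change either.

{\bf Step 1:} We may assume that $X$ maps holomorphically onto a smooth curve,
with connected fibers. Let $D$ be a general fiber and $\delta$ its Bott--Chern
class. Then $\ell(\delta)>0$ and $Q(\delta,\delta)=0$, so
$\int_D\beta\wedge\omega\neq0$ by \eqref{hodge}. If $D$ were K\"ahler, the
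$dd^c$-lemma would make $\beta|_D$ $dd^c$-exact, and this integral would
vanish. Therefore $b_1(D)$ is odd.

The form $\sigma$ restricts to zero on the fibers. Near $D$ it can be written
as $dz\wedge\eta$, where $z$ is a coordinate on the base and $\eta$ is a
relative holomorphic 1-form. For general $D$ we have $\eta|_D\neq0$, hence
$b_1(D)=2h^{1,0}(D)+1\geq3$. By Kodaira's classification, $D$ is elliptic.

On a surface with odd $b_1$, the intersection form is negative definite on the
de Rham classes of closed real $(1,1)$-forms (\cite[IV.2]{BHPV}). The closed
form $i\eta\wedge\bar\eta$ on $D$ has zero square, so it is exact. Thus $\eta$
vanishes on each smooth fiber $E$ of the elliptic fibration of $D$. This means
that $E$ is tangent to $\ker\sigma$. The normal bundle of $E$ in $X$ is an
extension of two trivial line bundles, so $h^0(N_{E/X})\leq2$.

{\bf Step 2:} Let $\mathcal H$ be the space of smooth connected compact curves
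in $X$. The curves tangent to $\ker\sigma$ form a closed analytic subset
$\mathcal H_\sigma$, with countably many irreducible components. The curves
$E$ of Step 1 cover almost all of each general $D$. By Fubini's theorem, some
component $B'$ of $\mathcal H_\sigma$ contains one of these curves and sweeps
out a set of positive measure. Then $\dim B'\geq2$. On the other hand,
$\dim_E\mathcal H\leq h^0(N_{E/X})\leq2$. Hence $B'$ is a 2-dimensional
component of $\mathcal H$. By Theorem \ref{compact}, it is Zariski open in a
compact component $B$ of the space of 1-cycles.

Two different curves of $B'$ cannot meet at a point where $\sigma\neq0$,
because only one leaf of $\ker\sigma$ passes through such a point. Thus the
universal family over $B$ maps bimeromorphically onto $X$. Resolving $B$ and
blowing up $X$, we obtain a holomorphic map $f:X\to B$ whose general fiber is
an elliptic curve tangent to $\ker\sigma$. Choose a Zariski open set
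$B^\circ\subset B$ over which $f$ is a submersion, and put
$X^\circ=f^{-1}(B^\circ)$. The fibers over $B^\circ$ have constant area $A$.

{\bf Step 3:} Let $b$ be a holomorphic 2-form on $X$. It is closed, and by
Proposition \ref{prop} its kernel contains the vertical vectors. So
$b=f^*b_B$ on $X^\circ$. We have
\[
A\int_{B^\circ}b_B\wedge\bar b_B=\int_Xb\wedge\bar b\wedge\omega<\infty .
\]
Square integrable holomorphic forms of top degree extend across proper
analytic subsets. Therefore $b_B$ is holomorphic on $B$, and
$h^{2,0}(X)=p_g(B)$. In particular, $\sigma=f^*\sigma_B$. We shrink $B^\circ$
so that $\sigma_B$ has no zeros on it.

{\bf Step 4:} We claim that the monodromy of $f$ has an invariant vector. By
\eqref{null}, the positive measure $T\wedge\sigma\wedge\bar\sigma$ is zero.
Thus the diagonal coefficient of $T$ in the vertical direction vanishes on
$X^\circ$. By positivity, so do the mixed coefficients. As $T$ is closed, it
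follows that $T=f^*T_B$ on $X^\circ$, where $T_B$ is a closed positive current
on $B^\circ$. For a Hermitian form $\omega_B$ on $B$,
\[
A\int_{B^\circ}T_B\wedge\omega_B
=\int_{X^\circ}T\wedge f^*\omega_B\wedge\omega<\infty .
\]
By the Skoda--El Mir theorem, $T_B$ extends to a closed current on $B$.

Consider the class $\kappa=[T_B+\sigma_B+\bar\sigma_B]\in H^2(B,\R)$. Its
product with $\bar\sigma_B$ is non-zero, so $\kappa$ is not a linear
combination of classes of curves. Hence its restriction to $B^\circ$ is
non-zero. However, by \eqref{dalpha}, its pullback to $X^\circ$ vanishes. In
the Leray spectral sequence, the kernel of
$H^2(B^\circ,\R)\to H^2(X^\circ,\R)$ is the image of
$H^0(B^\circ,R^1f_*\R)$. So the last group is non-zero. The invariant subspace
is rational, and by Poincar\'e duality there is a primitive
monodromy-invariant class $\gamma\in H_1(E,\Z)$.

{\bf Step 5:} Let $dw$ be the relative holomorphic 1-form on $X^\circ$ with
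period 1 on $\gamma$. Its period lattice is $\Z+\rho\Z$, where $\rho$ is a
multivalued holomorphic function with $\operatorname{Im}\rho>0$. The monodromy
changes $\rho$ by integers. Thus $-\operatorname{Im}\rho$ is a single-valued
negative pluriharmonic function on $B^\circ$. It extends to a
plurisubharmonic function on the compact surface $B$, so it is constant. Then
$\rho$ is constant too, and the vector field dual to $dw$ makes
$X^\circ\to B^\circ$ a principal $\C/(\Z+\rho\Z)$-bundle.

The map $b\mapsto f^*b\wedge dw$ is a bijection between holomorphic 2-forms on
$B^\circ$ and holomorphic 3-forms on $X^\circ$. It preserves the $L^2$-norms
up to a constant factor. Therefore $p_g(X)=p_g(B)$. By Step 3 and Claim
\ref{noW}, $\chi(\calo_X)=0$.
\end{proof}

\section{Pluriclosed metrics and Chern numbers}\label{final}

By the Atiyah--Singer index theorem, $\chi(\calo_X)=c_1c_2/24$ for every
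compact complex threefold.

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $X$ is not K\"ahler and $\chi(\calo_X)\neq0$. We show that all five
conditions fail.

Choose $\alpha,\beta,\sigma$ as in Claim \ref{data}. By Proposition
\ref{caseexact}, $\sigma\neq0$. By Proposition \ref{fibration}, all meromorphic
functions on $X$ are constant. Hence $p_g\leq1$, and Proposition \ref{prop}
gives $h^{2,0}=1$. Now Claim \ref{noW} shows that $p_g=0$ and
$\chi(\calo_X)=1$. So (a), (d) and (e) fail.

A connected unramified covering of $X$ of degree $d$ is pluriclosed,
non-K\"ahler, and has Todd genus $d$. By what we have just proved, $d=1$. So
(c) fails.

In particular, $b_1(X)=0$, and hence $h^{0,1}_{BC}=0$. By Theorem \ref{RT}
(iii), the space $H^{0,1}_A$ is 1-dimensional. It contains $H^1(X,\calo_X)$,
and it also contains the class of $\alpha$, which is not $\db$-closed. Thus
$H^1(X,\calo_X)=0$. Since $\chi(\calo_X)=1$ and $p_g=0$, we get
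$H^2(X,\calo_X)=0$. By the exponential sequence, every class in $H^2(X,\R)$ is
represented by a closed $(1,1)$-form. As $\beta$ is Aeppli exact,
$\int\beta\wedge x\wedge y=0$ for any two such forms $x,y$. By Poincar\'e
duality, $[\beta]$ has zero product with all of $H^2(X,\R)$. Finally,
$H^1(X,\calo_X)=0$ implies that exact real $(1,1)$-forms are $dd^c$-exact.
Since $\ell(\beta)>0$, the de Rham class $[\beta]$ is non-zero. So (b) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sG}]
If $\sigma=0$, then $T$ is a non-zero exact positive current. Its pairing with
a closed 4-form having strictly positive $(2,2)$-part would be both zero and
positive. Hence $\sigma\neq0$, and Propositions \ref{prop} and \ref{fibration}
apply.
\end{proof}

\begin{corollary}
A compact pluriclosed threefold with $p_g>h^{2,0}$ is K\"ahler. In particular,
this holds if the canonical bundle is trivial and there are no non-zero
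holomorphic 2-forms.
\end{corollary}
\begin{proof}
Otherwise $\chi(\calo_X)<0$ by Corollary \ref{count}, which contradicts Theorem
\ref{main} (a).
\end{proof}

\begin{remark}\label{sharp}
Up to a factor, $c_1c_2$ is the only linear combination of Chern numbers which
is bounded on non-K\"ahler pluriclosed threefolds. Indeed, let $S$ be a Hopf
surface. The blow-up of $S\times\C P^1$ at $k$ points has
$(c_1^3,c_1c_2,c_3)=(-8k,0,2k)$. The product of $\C P^1$ with the blow-up of
$S$ at $k$ points has $(c_1^3,c_1c_2,c_3)=(-6k,0,2k)$. Both are pluriclosed and
have $b_1=1$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{twistor}]
Let $h$ be the Euler class of the vertical tangent bundle of $\Tw(M)\to M$, and
$\nu\in H^4(M)$ the orientation class. Then $H^*(\Tw(M),\R)$ is a free
$H^*(M,\R)$-module with basis $1,h$, and $h$ has degree 2 on the fibers. The
standard computation (cf.\ \cite{Hitchin}), which does not use integrability,
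gives
\[
h^2=(2\chi+3\tau)\nu,\qquad c_1=2h,\qquad c_2=h^2+\chi\nu .
\]
Hence $c_1c_2=12(\chi+\tau)\neq0$.

Suppose that a non-zero class $y+\lambda h$, with $y\in H^2(M,\R)$, has zero
product with all classes of degree 2. Multiplying by $h$, we get $y=0$ and
$2\chi+3\tau=0$. Multiplying by $H^2(M,\R)$, we get $b_2(M)=0$. Then
$\tau=\chi=0$, contrary to the assumption. So the cup product is
non-degenerate, and Theorem \ref{main} (b) applies.
\end{proof}

{\small
\begin{thebibliography}{BHPV}

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven,
{\em Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[B]{Bismut} J.-M. Bismut, {\em A local index theorem for non K\"ahler
manifolds}, Math. Ann. 284 (1989), 681--699.

\bibitem[Ca]{Cav} G. R. Cavalcanti, {\em Hodge theory of SKT manifolds},
Adv. Math. 374 (2020), 107270.

\bibitem[CZ1]{CZ1} S. Chen, F. Zheng, {\em Fino--Vezzoni conjecture in
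arbitrary dimension}, arXiv:2612.25977.

\bibitem[CZ2]{CZ2} S. Chen, F. Zheng, {\em The verification of the
Streets--Tian conjecture}, arXiv:2612.28035.

\bibitem[Ch1]{Ch1} I. Chiose, {\em Obstructions to the existence of K\"ahler
structures on compact complex manifolds}, Proc. Amer. Math. Soc. 142 (2014),
3561--3568.

\bibitem[Ch2]{Ch2} I. Chiose, {\em The K\"ahler rank of compact complex
manifolds}, J. Geom. Anal. 26 (2016), 603--615.

\bibitem[CM]{CM} D. Conti, L. Marigliano, {\em Pluriclosed and balanced
metrics on compact complex manifolds}, arXiv:2612.39756.

\bibitem[D]{Dem} J.-P. Demailly, {\em Regularization of closed positive
currents of type $(1,1)$ by the flow of a Chern connection}, in: Contributions
to complex analysis and analytic geometry, Aspects Math. E26, Vieweg, 1994,
105--126.

\bibitem[DPS]{DPS} J.-P. Demailly, T. Peternell, M. Schneider,
{\em Pseudo-effective line bundles on compact K\"ahler manifolds},
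Internat. J. Math. 12 (2001), 689--741.

\bibitem[FPS]{FPS} A. Fino, M. Parton, S. Salamon, {\em Families of strong KT
structures in six dimensions}, Comment. Math. Helv. 79 (2004), 317--340.

\bibitem[FT]{FT} A. Fino, A. Tomassini, {\em Blow-ups and resolutions of strong
K\"ahler with torsion metrics}, Adv. Math. 221 (2009), 914--935.

\bibitem[GL]{GL} M. Green, R. Lazarsfeld, {\em Deformation theory, generic
vanishing theorems, and some conjectures of Enriques, Catanese and Beauville},
Invent. Math. 90 (1987), 389--407.

\bibitem[H]{Hitchin} N. J. Hitchin, {\em K\"ahlerian twistor spaces},
Proc. London Math. Soc. (3) 43 (1981), 133--150.

\bibitem[RT]{RT} G. Ren, K. Tang, {\em A K\"ahler criterion for compact
pluriclosed threefolds}, arXiv:2612.20003.

\bibitem[T]{Taubes} C. H. Taubes, {\em The existence of anti-self-dual
conformal structures}, J. Differential Geom. 36 (1992), 163--253.

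\bibitem[TW]{TW} V. Tosatti, B. Weinkove, {\em The complex Monge--Amp\`ere
equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010),
1187--1195.

\bibitem[V]{V} M. Verbitsky, {\em Rational curves and special metrics on
twistor spaces}, Geom. Topol. 18 (2014), 897--909.

\end{thebibliography}
}

\end{document}
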